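\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{problem}{Problem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{algo}{Algorithm}
\newtheorem*{remark}{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
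\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\spn}{span}

\title{Rational representations of finite groups are decomposable\\ from their generators in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a Las Vegas algorithm that takes matrices generating a finite subgroup of $\GL_d(\Q)$ and decomposes $\Q^d$ exactly into irreducible rational representations. Its expected number of bit operations is polynomial in the length of the input, although the group may have order $2^dd!$. The group, the generators and the Schur indices are arbitrary, and neither a Riemann hypothesis nor a factoring oracle is used. The same holds over any abelian number field, in time polynomial also in its conductor. The proof combines a polynomial-time form of the Brauer--Witt reduction for matrix groups with a method for decomposing cyclotomic algebras that computes no class group. As a by-product we solve norm equations in cyclic extensions of $2$-power degree inside cyclotomic fields in polynomial time, given the factorisation of the right-hand side.
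\end{abstract}

\section{Introduction}

Let $\rho:G\to\GL_d(\Q)$ be a representation of a finite group on $V=\Q^d$. By Maschke's theorem
\[
V\cong V_1^{\oplus a_1}\oplus\cdots\oplus V_r^{\oplus a_r},
\]
where the $V_k$ are pairwise non-isomorphic and irreducible over $\Q$. Our only input is a list of matrices $\rho(g_1),\dots,\rho(g_s)$ for some generators of $G$, so we identify $G$ with its image. We study two problems.

\begin{problem}\label{prob:irr}
Construct rational matrices $\rho_k(g_i)$ for each irreducible constituent $V_k$.
\end{problem}

\begin{problem}\label{prob:block}
Find $Q\in\GL_d(\Q)$ such that, for all $g\in G$,
\[
Q^{-1}\rho(g)Q=\rho_1(g)^{\oplus a_1}\oplus\cdots\oplus\rho_r(g)^{\oplus a_r}.
\]
\end{problem}

Throughout, \emph{polynomial time} refers to a randomised algorithm whose answer is always correct and whose expected number of bit operations is polynomial in the input length.

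\begin{theorem}\label{thm:main}
Problems \ref{prob:irr} and \ref{prob:block} can be solved in polynomial time.
\end{theorem}

Corollary \ref{cor:abelian} extends this to abelian number fields. By Brauer's theorem these include a splitting field for every finite group.

\bigskip

Our starting point is the work of Olver \cite{Olv}, who decomposes orthogonal representations of $S_n$, given on the Coxeter generators, in a number of real operations polynomial in $n$ and $d$. This avoids the sums over the group, and the lists of all irreducible representations, on which projection methods such as \cite{HP} are based. The method depends on the Jucys--Murphy elements, and \cite{Olv} asks for an extension to other Coxeter groups and for rigorous control of rounding errors. For exact input, our results give exact output for every finite group and every generating set.

Exact algorithms have a longer history. Friedl and R\'onyai \cite{FR} compute the homogeneous components $V_k^{\oplus a_k}$ in polynomial time, and the maximal orders of Ivanyos and R\'onyai \cite{IR} give the multiplicities $a_k$. Babai and R\'onyai \cite{BR} and Eberly \cite{Ebe} find the absolutely irreducible constituents in polynomial time by extending the field. These methods leave open how to split a homogeneous component over the given field.

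That question asks for a minimal left ideal in a simple algebra over a number field. For general algebras it is at least as hard as quadratic residuosity \cite{Ron}. The algorithm of Ivanyos, R\'onyai and Schicho \cite{IRS} is exponential in the degrees of the algebra and of its centre. Kutas and Montessinos \cite{KM} split matrix algebras in quantum polynomial time under the generalised Riemann hypothesis. For finite groups there are effective practical methods \cite{PS,Sou,Fie,Ste}, but they come without polynomial bounds.

Our proof has two parts. The first passes from $G$ to small sections that span cyclotomic algebras. Suitable sections exist by the Brauer--Witt theorem, and Unger \cite{Ung} uses such subgroups to compute Schur indices. We show how to find them in polynomial time, however large $G$ is. The second part decomposes cyclotomic algebras. As in \cite{Sim,Fie}, we solve a cocycle equation in a group of $S$-units. However, we need only a small part of that group, which we reach through Stickelberger's theorem and the Gentry--Szydlo algorithm \cite{GS,LS}.

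\bigskip

A small example shows why number theory enters. For an odd prime $p$, let $G=Q_8\times C_p$ act by left multiplication on the quaternion algebra
\begin{equation}\label{eq:example}
V=K\oplus Ki\oplus Kj\oplus Kij,\qquad K=\Q(\zeta_p).
\end{equation}
This representation is homogeneous. A proper non-zero invariant subspace amounts to a solution of $x^2+y^2=-1$ in $K$. For $p=7$ there is none. For $p=3$ the element $1+\zeta_3i+\zeta_3^2j$ has reduced norm zero and generates an invariant subspace of half the dimension.

\bigskip

The remaining sections are arranged in this order.

\noindent Section \ref{sec:tools}: We collect the known algorithms that we use.

\noindent Section \ref{sec:groups}: We reduce an arbitrary finite matrix group to cyclotomic algebras.

\noindent Section \ref{sec:sample}: We construct field elements with prescribed local behaviour and one further prime.

\noindent Section \ref{sec:split}: We solve cocycle equations over cyclotomic fields.

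\noindent Section \ref{sec:index}: We find the simple module of a cyclotomic algebra of any Schur index.

\noindent Section \ref{sec:alg}: We assemble the algorithms and prove Theorem \ref{thm:main} and its corollaries.

\noindent Sections \ref{sec:ex} and \ref{sec:future}: We give examples and open questions.

\begin{remark}
The results cited for Section \ref{sec:groups} rest on the classification of finite simple groups. The exponents in our bounds are large, and we make no claim of practicality.
\end{remark}

\section{Computing with fields, algebras and matrix groups}\label{sec:tools}

We use the standard polynomial-time algorithms for linear algebra over $\Z$ and over fields, lattice reduction, factoring polynomials, ideal arithmetic and weak approximation. We can also make an order maximal at a \emph{given} prime and decompose that prime; see \cite{Len}. Given a number field, the bit size of an element and its logarithmic Weil height $h$ bound each other polynomially. The parameters $f$, $M$ and $N$ below always count in unary.

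The central primitive idempotents of a semisimple $\Q$-algebra can be found in polynomial time \cite{FR}. So can the local indices of a simple algebra at the places above a given prime \cite{IR}. At real places the local indices are read from the signature of the trace form.

The \emph{length} of a module over a simple algebra is its number of simple summands. A simple algebra spanned by a finite group of $d\times d$ rational matrices is split at all primes not dividing the group order, and hence at all primes above $d+1$. We can therefore compute its Schur index, and with it the length of any module.

Beals and Babai \cite{BB} perform the following tasks in polynomial time for finite subgroups of $\GL_d(\Q)$: testing membership, finding the order and Sylow subgroups, and finding a composition series together with a faithful permutation representation, of polynomial degree, of each factor.

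Membership tests give normal closures, and stabilisers in actions of polynomial degree. They also give coordinates in elementary abelian sections and in products of simple sections, by sifting through a subgroup chain with polynomial indices. To obtain a chief series, take the normal closures of the terms of a composition series. Each resulting factor is a non-abelian chief factor or has prime-power order. Refine the latter by its Frattini series and then by composition series of modules over a small prime field.

Sizes stay bounded in these computations. The span of $G$ has a basis of words $b_i$ of length at most $d^2$, and $g\in G$ is determined linearly by the traces of the $gb_i$, which are integers in $[-d,d]$. Hence the elements of $G$ have polynomial size and a common denominator of polynomial size. It follows that the image of a central idempotent of $\Q H$, for any $H\le G$, has polynomial size too.

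\begin{definition}
Let $L=\Q(\zeta_f)$, $\Gamma\le\Gal(L/\Q)$ and $K=L^\Gamma$. A normalised $2$-cocycle $\alpha:\Gamma^2\to L^\times$ defines the \emph{crossed product} $\bigoplus_\sigma Lu_\sigma$, with
\[
u_\sigma x=\sigma(x)u_\sigma,\qquad u_\sigma u_\tau=\alpha(\sigma,\tau)u_{\sigma\tau}.
\]
This is a simple algebra with centre $K$. It is a \emph{cyclotomic algebra} if the values of $\alpha$ are roots of unity.
\end{definition}

\section{From matrix groups to cyclotomic algebras}\label{sec:groups}

Fix a prime $\ell$. A group is \emph{hyperelementary} if it has the form $C\rtimes P$, with $C$ cyclic of order prime to $\ell$ and $P$ an $\ell$-group. Such groups are supersolvable.

Let $H$ be a finite group of rational matrices, of dimension at most $d$, that spans a simple algebra $B$. Let $W$ be the simple $B$-module.

\begin{definition}
A subgroup $H'\le H$ is \emph{good} if, for some simple $\Q H'$-module $W'$, the multiplicity of $W$ in $\Ind_{H'}^HW'$ is prime to $\ell$.
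\end{definition}

Goodness can be tested in polynomial time. If the multiplicity is non-zero, then $W'$ belongs to a simple component $B'=\spn(H')z'$. The multiplicity is then the length of $Be'$ for a primitive idempotent $e'\in B'$. This is the length of $Bz'$ over $B$ divided by the length of $B'$ over itself.

To find a proper good subgroup, it therefore suffices to list polynomially many proper subgroups of which one is good.

\begin{lemma}\label{lem:cover}
Let $\mathcal F$ be a family of subgroups of a quotient $\bar H$ of $H$. If every hyperelementary subgroup of $\bar H$ is conjugate into a member of $\mathcal F$, then the preimage of some member is good.
\end{lemma}

\begin{proof}
Solomon's induction theorem \cite[Theorem 8.10]{Isa} gives an integer $u$ prime to $\ell$ such that $u\cdot1_{\bar H}$ is an integer combination of the characters $\Ind_J^{\bar H}1$ with $J$ hyperelementary. Inflate to $H$ and multiply by the character of $W$. Then $u[W]$ is an integer combination of modules induced from simple modules of the preimages. Compare the multiplicities of $W$ on the two sides.
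\end{proof}

There may be exponentially many normal subgroups of index $\ell$, but we never need to inspect many.

\begin{lemma}\label{lem:many}
Any $d^2+1$ distinct normal subgroups of index $\ell$ in $H$ include a good one.
\end{lemma}

\begin{proof}
At most $d^2$ complex linear characters occur in $W\otimes W^*$. So for one of the subgroups $H'$, no non-trivial character of $H/H'$ occurs. Then $\End_{H'}W=\End_HW$, and $H'$ spans $B$ by the double centraliser theorem. Taking $W'=W$ gives multiplicity one.
\end{proof}

For non-abelian chief factors we use a set on which hyperelementary groups have fixed points. The set may be large, but it has few orbits.

\begin{lemma}\label{lem:simple}
Let $T$ be a non-abelian simple permutation group of degree $n$. There is a finite $\Aut(T)$-set $X$ with these properties.
\begin{enumerate}
\item $T$ fixes no point, but every supersolvable subgroup of $\Aut(T)$ fixes a point.
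\item In time polynomial in $n$ one can apply an automorphism to a point, list representatives of the $T$-orbits, and compute the coset $\{t\in T:t\xi=\xi'\}$ for given $\xi,\xi'\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use two observations. A non-trivial normal subgroup of a supersolvable group $J$ contains a subgroup of prime order that is normal in $J$. Also, $T$ normalises no subgroup of prime order in $\Aut(T)$, since $T$ is perfect and has trivial centraliser.

By \cite{Kan} (see also \cite{KLM}), either $|T|\le n^{O(1)}$, or $T$ is alternating of degree at least $7$ or classical of dimension at least $13$. In the last two cases its natural action can be constructed in polynomial time. For a classical group this includes the natural module $U$ and its form, and $|U|\le n^{O(1)}$.

In the small and alternating cases let $X$ be the set of subgroups of prime order in $\Aut(T)$. Property 1 follows from the observations. Property 2 follows by enumeration in the small case, as $T$ is $2$-generated, and from cycle structures in the alternating case.

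Now let $T$ be classical, with $U$ defined over a field $\FF$ of characteristic $p$. We regard odd-dimensional orthogonal groups in characteristic $2$ as symplectic. All automorphisms are induced by semilinear similarities of $U$ and, in the linear case, by dualities \cite[Chapter 2]{KL}. Let $\Delta\trianglelefteq\Aut(T)$ be the image of the linear similarities. Let $X$ consist of the subgroups of $\Delta$ of prime order different from $p$, together with
\begin{itemize}
\item the flags $0\ne U_1\subseteq U_2\ne U$, in the linear case;
\item the lines and the non-zero totally singular subspaces, in the other cases.
\end{itemize}
The group $T$ fixes none of these.

\emph{Fixed points.} Let $J\le\Aut(T)$ be supersolvable. Suppose first that $J$ normalises a subgroup $\langle x\rangle\le\Delta$ of prime order, as it does when $J\cap\Delta\ne1$. We need only treat order $p$. Take the unipotent lift of $x$, and let $y$ be the last non-zero power of $x-1$. In the linear case $J$ fixes the flag $\operatorname{im}y\subseteq\ker y$. Otherwise $J$ fixes the totally isotropic space $\operatorname{im}y$. Its singular vectors form a subspace of codimension at most one, so $J$ fixes a line or a non-zero totally singular subspace.

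Suppose instead that $J\cap\Delta=1$. The semilinear part $J_0$ of $J$ then embeds in $\Aut(\FF)$. Norms of finite fields are surjective, so a generator of $J_0$ lifts to a semilinear map of the same order. Its fixed vectors form a space $U_0$ over the fixed field, with $U=U_0\otimes\FF$. If $J=J_0$, then $J$ fixes the line through a vector of $U_0$. Otherwise we are in the linear case, and an element of $J\setminus J_0$ induces an anti-automorphism $*$ of order two on $\End(U_0)$. The group $\{x:xx^*=1\}$ is the isometry group of a reflexive form on $U_0$, so it contains a non-scalar element. Hence $J$ centralises an element of prime order in $\Delta$, and the previous paragraph applies.

\emph{Algorithms.} Let $I$ be the isometry group of $U$, with $I=\GL(U)$ in the linear case. Its derived group maps onto $T$ and has index at most $4|\FF|$, so it suffices to obtain property 2 for $I$. For subspaces and flags this is linear algebra and Witt's extension theorem.

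A remaining point of $X$ is generated by the image of a semisimple similarity $x$. Running over powers and scalar multiples, we must find all $g\in I$ with $gx=x'g$, where $x$ and $x'$ have the same multiplier. The algebra $\FF[x]$ is a product of fields and is stable under the adjoint. Correspondingly $U$ is an orthogonal sum of classical spaces over these fields and of dual pairs, and $C_I(x)$ is the product of their isometry groups \cite{Wal}. By Witt's theorem on these summands, if some $g$ exists then every equivariant isometric embedding of an $\FF[x]$-submodule extends to such a $g$. We can therefore build $g$ by adding one module generator at a time and trying all $|U|$ images. With $x'=x$, the same procedure gives coset representatives along a stabiliser chain of $C_I(x)$.

Finally, $U$ is an orthogonal direct sum of $\FF[x]$-submodules with at most two generators $v_1,v_2$. A summand of dimension $e$ is described by $O(e)$ scalars: the minimal polynomials, the multiplier, the values of the form on $(v_i,x^kv_j)$ for $|k|<e$, and those of any quadratic form on the $v_i$. There are thus only $|U|^{O(1)}$ possible descriptions. Enumerate them and keep those that describe a similarity of the required order on a space isometric to $U$. This gives representatives of all orbits.
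\end{proof}

\begin{proposition}\label{prop:descent}
If $H$ is not hyperelementary, a proper good subgroup can be found in polynomial time.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:many} we may assume that $H$ has at most $d^2$ normal subgroups of index $\ell$. A chief series gives a quotient $\bar H$ that is not hyperelementary, with a minimal normal subgroup $N$ such that $\bar H/N=C\rtimes P$ is hyperelementary. We construct a family of proper subgroups for Lemma \ref{lem:cover}.

A maximal subgroup of $C\rtimes P$ is either normal of index $\ell$ or conjugate to $C^r\rtimes P$ for a prime $r$ dividing $|C|$, where $C^r$ is the group of $r$th powers. Include the preimages of these subgroups. It remains to cover the hyperelementary $J$ with $JN=\bar H$.

Suppose that $N$ is an elementary abelian $r$-group. Then $J\cap N$ is normal in $\bar H$ and $J\ne\bar H$, so $J$ is a complement to $N$. The classes of complements, if any exist, correspond to $H^1(C\rtimes P,N)$. If $r=\ell$, then $C$ acts non-trivially on $N$, as otherwise $\bar H$ would be hyperelementary. Hence $N^C=0$ and $H^1=0$. If $r\ne\ell$, the Sylow $r$-subgroup $C_r$ of $C$ acts trivially on $N$, and restriction identifies $H^1$ with $\Hom_{\bar H}(C_r,N)$. This has order at most $r$, because $C_r$ is cyclic and $N$ is irreducible. We include one complement from each class. They are found by lifting a polycyclic presentation of $\bar H/N$, which is a linear system over $\FF_r$.

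Suppose that $N$ is a product of $k$ non-abelian simple groups. Let $T$ be one of them and $H_1$ its normaliser, which acts on the set $X$ of Lemma \ref{lem:simple}. For each $T$-orbit $O\subseteq X$ that is stable under $H_1$, put
\[
Y_O=\{\phi:\bar H\to O\ :\ \phi(h_1h)=h_1\phi(h)\text{ for }h_1\in H_1\}.
\]
The group $\bar H$ acts on $Y_O$ by right translation. Evaluation at coset representatives identifies $Y_O$ with $O^k$, on which the factors of $N$ act coordinatewise. So $N$ is transitive on $Y_O$, and the stabiliser of a point $\phi$ is proper because $|O|>1$. This stabiliser is generated by $N_\phi$ and one element fixing $\phi$ from each coset $Nh$, where $h$ runs over generators of $\bar H$. Lemma \ref{lem:simple} computes all of these coordinate by coordinate. We include one such stabiliser for each $O$.

Now let $J$ be hyperelementary with $JN=\bar H$. The group $J\cap H_1$ fixes some $\xi\in X$. Since $H_1=(J\cap H_1)N$, the orbit $O=T\xi$ is stable under $H_1$. The rule $\phi(h_1j)=h_1\xi$, for $j\in J$, defines a point of $Y_O$ fixed by $J$. Hence $J$ is conjugate into an included subgroup.
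\end{proof}

\begin{theorem}\label{thm:BW}
Let $A$ be a simple component of $\spn(G)$. In polynomial time one can find a subalgebra $B\subseteq A$, possibly with a different identity, and an isomorphism of $B$ with a cyclotomic algebra having $\varphi(f)\le d$, such that $AI$ has length prime to $\ell$ for every minimal left ideal $I$ of $B$.
\end{theorem}

\begin{proof}
We maintain a finite group $H\subset A$ whose identity is an idempotent $z$ and whose span $B$ is simple. We regard $H$ as a matrix group on $zV$. The invariant is that $Ae$ has length prime to $\ell$ for a primitive idempotent $e\in B$. Initially $H$ is the image of $G$ in $A$.

If $H$ is not hyperelementary, Proposition \ref{prop:descent} gives a proper good subgroup $H'$ and a component $\spn(H')z'$ witnessing goodness. Replace $H$ by $H'z'$. If $Be'\cong(Be)^{\oplus a}$ then $Ae'\cong(Ae)^{\oplus a}$, so the invariant persists.

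If $H$ is hyperelementary, find an abelian normal subgroup $C$ with $C_H(C)=C$. To do so, repeatedly enlarge $C$ by a minimal normal subgroup of $H/C$ inside $C_H(C)/C$, which has prime order. Suppose $\spn(C)$ is not a field. Take a primitive idempotent $z'$ of it and its stabiliser $H'$ under conjugation, which is proper because $B$ is simple. Since $z'hz'=0$ for $h\notin H'$, we have $\spn(H'z')=z'Bz'$. Primitive idempotents of this simple algebra are primitive in $B$, so we may again replace $H$ by $H'z'$.

Otherwise $\spn(C)=\Q(\zeta_f)$ with $C=\langle\zeta_f\rangle$, and $H/C$ embeds in its Galois group. Coset representatives of $C$ define a cocycle with values in $C$. Its crossed product is simple and maps onto $B$, so it is isomorphic to $B$, and we stop.

Each step at least halves $|H|$. At every stage $z$ is a product of at most $1+\log_2|G|$ images of central idempotents of group algebras of subgroups of $G$, and $H\subseteq Gz$. All sizes therefore remain polynomial.
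\end{proof}

\section{Sampling elements with one extra prime}\label{sec:sample}

We will need elements with prescribed local behaviour whose ideals are prime up to known factors and $N$th powers. Sampling of this kind has been analysed under a Riemann hypothesis by random walks on the Arakelov class group \cite{dB}. We borrow that viewpoint, and the squaring and reduction method of \cite{Sch}. Because we work modulo $N$th powers, the analysis can be made unconditional.

\begin{definition}
Let $F$ be a number field and $M$ an even integer. The pair $(F,M)$ is \emph{admissible} if $F$ is reached from $\Q$ by a tower of Galois extensions, and every prime $p\nmid M$ lies below a prime of $F$ with odd ramification index.
\end{definition}

\begin{lemma}\label{lem:primes}
Let $F'/F$ be abelian of degree $k$, with conductor dividing $\fm\infty$. Suppose $\log y$ exceeds a suitable fixed polynomial in $[F:\Q]$, $\log|D_F|$ and $\log\Nm\fm$.
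\begin{enumerate}
\item At most $1.1\,y/(k\log y)$ primes of norm at most $y$ split completely in $F'$.
\item Suppose also that $(F,M)$ is admissible, that $\fm$ divides a power of $M$, and that $\log y$ exceeds a suitable polynomial in $M$. Then each element of $\Gal(F'/F)$ is the Frobenius of $(1\pm0.1)\,y/(k\log y)$ primes of degree one and norm at most $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this range, \cite[Theorem 1.4]{TZ} gives the number of primes with Frobenius $\sigma$ as
\[
k^{-1}\bigl(\operatorname{Li}(y)-\chi(\sigma)\operatorname{Li}(y^\beta)\bigr),
\]
with relative error below any fixed constant. The second term is present only if a real character $\chi$ has an exceptional zero $\beta$. Taking $\sigma=1$ proves the first claim.

For the second, $\beta$ is a zero of the zeta function of the field $F_\chi$ cut out by $\chi$, which is again reached by a tower of Galois extensions. By Stark \cite[Theorem 3 and Lemma 10]{Sta}, either $1-\beta\gg1/\log|D_{F_\chi}|$, or $\beta$ is a zero of the zeta function of a quadratic subfield of $F_\chi$. Admissibility makes that subfield unramified outside $M$. Its discriminant is then at most $4M$ in absolute value, and so $1-\beta\gg1/M$. In both cases the second term is negligible. So are the $O([F:\Q]\sqrt y)$ primes of higher degree, since $\log k$ is polynomially bounded.
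\end{proof}

Let $\nu_F(p)$ be the number of primes of $F$ of norm $p$, and put
\[
R(F,\Lambda)=\exp\sum_{p>\Lambda^2}\nu_F(p)\,p^{-1-1/\Lambda}.
\]
For $M\le\Lambda$ and any function $g\ge0$ on $(\Z/M)^\times$, the Brun--Titchmarsh inequality and partial summation give
\begin{equation}\label{eq:BT}
\sum_{p>\Lambda^2}g(p)\,p^{-1-1/\Lambda}\ll\operatorname{mean}(g)\log\Lambda.
\end{equation}
In particular $R(F,\Lambda)=\Lambda^{O(1)}$ when $F\subseteq\Q(\zeta_M)$, since $\nu_F$ then has mean one.

\begin{lemma}\label{lem:sample}
Let $(F,M)$ be admissible, with an integral basis of $F$ given. Let $\Lambda$ bound $M$, $N$, $[F:\Q]$, $\log|D_F|$ and the size of the description of $F$. Given a fractional ideal $\fa$ and $w_0\in F^\times$, one can find $w\in F^\times$, a fractional ideal $\fb$ and a prime $\fr\nmid M$ of degree one such that
\[
(w)=\fa\fr\fb^N\ \text{ away from }M,\qquad w/w_0\in F_v^{\times N}\ \text{ for all }v\mid M\infty.
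\]
The expected time is polynomial in $\Lambda$, $R(F,\Lambda)$ and the input size.
\end{lemma}

\begin{proof}
Replacing $\fa$ by the part of $\fa/(w_0)$ prime to $M$, we may assume that $w_0=1$ and that $\fa$ is prime to $M$. Put $n=[F:\Q]$. Call a quantity \emph{moderate} if its logarithm is polynomially bounded. Choose a moderate power $\fm$ of $M$ such that elements congruent to $1$ modulo $\fm$ are $N$th powers at all $v\mid M$. Write $x\equiv1$ if $x$ is totally positive and congruent to $1$ modulo $\fm$.

Let $h_\fm$ be the ray class number modulo $\fm\infty$, and let $P$ be the product of the primes up to $\Lambda^2$. Both are moderate. The integral ideals prime to $P$ in a given ray class have density $\varrho/h_\fm$, where
\[
\varrho=\operatorname*{Res}_{s=1}\zeta_F(s)\cdot\prod_{\fp\mid P}(1-1/\Nm\fp).
\]
The completed function $s(s-1)|D_F|^{s/2}\gamma_F(s)\zeta_F(s)$ increases for $s\ge1$, by its Hadamard product, while the gamma factor $\gamma_F$ decreases on $[1,2]$. Evaluating at $s=1+1/\Lambda$ gives
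\begin{equation}\label{eq:rho}
\varrho\ll\prod_{\fp\nmid P}(1-\Nm\fp^{-s})^{-1}\ll R(F,\Lambda).
\end{equation}

\emph{A random experiment.} The logarithms of the units $\equiv1$ form a lattice $\mathcal L$ in the usual trace-zero hyperplane $\mathcal H$. Its covering radius is moderate, by the standard upper bound for regulators and lower bound for heights. For $u\in\mathcal H$ let
\[
\Omega_\fa(u)=\bigl\{x\in\fa:\ x\equiv1,\ \ x\fa^{-1}\text{ prime to }P,\ \ |x|_v\le e^{u_v}(X\Nm\fa)^{1/n}\text{ for }v\mid\infty\bigr\}.
\]
This is a union of cosets of $\fa\fm P$, intersected with a box. By the arithmetic--geometric mean inequality, after any rescaling of the coordinates with determinant one, non-zero vectors of an ideal have length at least the $n$th root of its norm. By Minkowski's second theorem its covering radius is then a moderate multiple of that root. So for a large moderate $X$ we have $|\Omega_\fa(u)|\approx c_0X$, with $c_0$ independent of $u$ and $X$. The relative error can be made smaller than the reciprocal of any prescribed moderate quantity.

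Choose $u$ uniformly modulo $\mathcal L$, and then $x$ uniformly in $\Omega_\fa(u)$. Let $\mathfrak i$ be an integral ideal prime to $P$ in the ray class of $\fa^{-1}$. The mean number of generators of $\fa\mathfrak i$ in $\Omega_\fa(u)$ is proportional to the volume of a simplex. It equals $\Phi(\Nm\mathfrak i/X)$, where
\[
\Phi(y)=c_1(\log(1/y))^{\dim\mathcal H}\ \ (y\le1),\qquad\Phi(y)=0\ \ (y>1).
\]
Summing over $\mathfrak i$ and letting $X\to\infty$ shows that $c_0=(\varrho/h_\fm)\int_0^1\Phi$.

Now sum only over primes of degree one. For moderate $X$, Lemma \ref{lem:primes} applies to all norms between $\sqrt X$ and $X$. The interval $[X^{-1/2},1]$ carries most of the measure $-y\,d\Phi(y)$ once $\log X$ is a large multiple of $n$. By partial summation the sum is at least $X\int_0^1\Phi/(4h_\fm\log X)$. Hence $x\fa^{-1}$ is a prime of degree one with probability $\gg1/(\varrho\log X)$. By \eqref{eq:rho}, this is large enough.

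\emph{Carrying it out.} Choose $u_0$ uniformly in a unit cube of $\mathcal H$, to polynomially many bits. For a polynomially bounded $J$, the point $u=2^JNu_0$ is nearly uniform modulo $\mathcal L$. The elements of $\Omega_\fa(u)$ are too long to write down, so we divide them by an $N$th power.

Rounding in a reduced lattice basis gives an algebraic integer $x_0\equiv1$ whose embeddings are very close to a common moderate multiple of $(e^{u_{0,v}})_v$. Given the ideal $(x_j)$, round in the same way to find $\gamma_j\in(x_j)^2$ with $\gamma_j\equiv1$ and with all embeddings very close to $T\Nm(x_j)^{2/n}$. Here $T$ is moderate and independent of $j$. Put $x_{j+1}=x_j^2/\gamma_j$, and store only its ideal. The inverse of this ideal is integral with norm about $T^n$, so sizes do not grow.

The projection of $(\log|x_J|_v)_v$ to $\mathcal H$ is $2^Ju_0$, up to rounding errors magnified by at most $2^{J+1}$. Put $\fb=(x_J)^{-1}$. Division by $x_J^N$ carries $\Omega_\fa(u)$ to $\Omega_{\fa\fb^N}(0)$, up to a tiny change in the box. To sample $w$ from the latter set, choose a permitted residue class uniformly and round a uniform point of the box into it. Polynomial precision makes all errors much smaller than the success probability. Repeat the experiment until $w(\fa\fb^N)^{-1}$ has prime norm.
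\end{proof}

\section{Solving cocycle equations via Stickelberger's theorem}\label{sec:split}

Let $L=\Q(\zeta_f)$ with $4\mid f$, let $\Gamma\le\Gal(L/\Q)$, and let $K=L^\Gamma$. Complex conjugation is written $\iota$ or with a bar, and $L^+,K^+$ are the real subfields. Coboundaries are
\[
\delta x(\sigma)=\sigma(x)/x,\qquad\delta b(\sigma,\tau)=b_\sigma\,\sigma(b_\tau)/b_{\sigma\tau}.
\]
To \emph{solve} a cocycle $\alpha$ is to find $b$ with $\delta b=\alpha$.

We may replace $f$ by a polynomially larger multiple and inflate $\alpha$. Indeed, a solution over the larger field $L'$ restricts to a $1$-cocycle on $\Gal(L'/L)$. Hilbert's Theorem 90, which is linear algebra, writes this as $\delta x$, and dividing by $\delta x$ gives a solution over $L$.

Ideals in this section are taken away from $f$. They form a permutation module for $\Gamma$. A $1$-cocycle $\mathfrak z$ of ideals equals $\delta\fa$, where $\fa^{-1}$ is the ideal sum $\sum_\sigma\mathfrak z_\sigma$.

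\begin{definition}
A \emph{prepared cocycle} is a pair $(\alpha,\fc)$ in which $\alpha$ is a coboundary with values in $L^\times$, and $\fc$ is a $1$-cochain of ideals with $(\alpha)=\delta\fc$. No factorisations are assumed.
\end{definition}

We use two deterministic polynomial-time algorithms. The first, due to Lenstra and Silverberg \cite{LS} and extending \cite{GS}, takes a fractional ideal of $\Z[\zeta_f]$ and finds a generator $x$ with $x\bar x=1$ if there is one. The second, due to Ge \cite{Ge}, finds the lattice of multiplicative relations among given elements of a number field.

The next lemma detects powers by residue characters, an idea due to Adleman \cite{Adl}.

\begin{lemma}\label{lem:saturate}
Let $Y\subset L^\times$ be a finite set containing $\zeta_f$, and let $U$ be the group of elements of $L^\times$ having a positive power in $\langle Y\rangle$. Then $U/\langle Y\rangle$ is finite. In polynomial time one can find generators of the subgroup $U'$ of elements whose order modulo $\langle Y\rangle$ divides a power of $|\Gamma|$.
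\end{lemma}

\begin{proof}
Modulo torsion, an element of $U$ is a product of rational powers of elements of $Y$. Removing the integer parts of the exponents gives a representative of its coset with height at most $\sum_{y\in Y}h(y)$. Such elements have polynomial size, so $\log[U:\langle Y\rangle]$ is polynomially bounded.

We enlarge $\langle Y\rangle$ one generator at a time, keeping the rational exponents and reducing them in this way. For a prime $\ell$ dividing $|\Gamma|$, we need the space $Z$ of exponent vectors modulo $\ell$ for which the product of the current generators is an $\ell$th power. A product that is not an $\ell$th power in $L$ is not one in $L(\zeta_\ell)$. By Lemma \ref{lem:primes}, its $\ell$th power residue symbol is non-trivial with probability at least $1/3$ at a random degree-one prime of $L(\zeta_\ell)$ of suitable polynomial bit length. So polynomially many symbols cut out $Z$ with high probability. We verify this by extracting $\ell$th roots for a basis.

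If all these roots lie in the current group, as Ge's algorithm decides, its index in $U$ is prime to $\ell$. Otherwise we adjoin a root, which at least halves the index.
\end{proof}

Stickelberger relations were used algorithmically in \cite{CDW} to find short vectors. Here they supply the elements $b/\bar b$ once $b\bar b$ has been prescribed.

\begin{proposition}\label{prop:core}
Let $(\alpha,\fc)$ be prepared. Suppose we are given a totally positive $1$-cochain $s$ in $L^+$ with $\delta s=\alpha\bar\alpha$ and $(s)=\fc\bar\fc$. Then $\alpha$ can be solved in polynomial time.
\end{proposition}

\begin{proof}
\emph{Choice of primes.} Multiply $f$ by $7\cdot2^j$, where $2^j$ is the least power of two exceeding $7f$. Let $2^k$ exactly divide the new $f$. An odd prime $p\not\equiv-1\pmod{2^k}$ has no power congruent to $-1$ modulo $2^k$, so the primes above it split in $L/L^+$. The primes above $2$ split as well, since $2$ splits in $\Q(\sqrt{-7})$. In particular all primes dividing $f$ split in $L/L^+$.

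Let $S$ consist of
\begin{itemize}
\item the primes dividing $f$;
\item the least prime in each class $a\in\Gal(L/K^+)\subseteq(\Z/f)^\times$ with $a\not\equiv-1\pmod{2^k}$;
\item polynomially many random primes congruent to $1$ modulo $f$, of polynomial bit length.
\end{itemize}
The primes of the second kind are $f^{O(1)}$ by Linnik's theorem. All primes above $S$ split in $L/L^+$.

By Lemma \ref{lem:primes}, the primes of $L$ above $S$ generate its class group with high probability. Assume that they do; if the final linear system has no solution, we start again. The image of $\Gal(L/K^+)$ modulo $2^k$ contains $-1$ and $1+2^{k-1}$. The classes $a$ above therefore make up more than half of that group, and so generate it. By class field theory, the narrow class group of $K^+$ modulo norms from $L$ is a quotient of $\Gal(L/K^+)$. Hence the primes of $K^+$ above $S$ generate its narrow class group.

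\emph{A special solution exists.} We claim that some solution $b$ satisfies
\begin{equation}\label{eq:special}
b\bar b=s,\qquad(b)=\fc\ \text{ away from }S.
\end{equation}
Start with any solution $b$. The totally positive $1$-cocycle $z=s/(b\bar b)$ equals $\delta t$, where $t=(\sum_\sigma z_\sigma)^{-1}$ is totally positive. Also $\fc/(b)=\delta\fa$ for some ideal $\fa$. The ideal $(t)/(\fa\bar\fa)$ is fixed by $\Gamma$ and $\iota$, so it comes from $K^+$. Multiplying $t$ by a totally positive element of $K^+$, we arrange that $(t)=\fa\bar\fa$ away from $S$.

Now $t$ has even valuation at every prime inert in $L/L^+$, and no finite prime ramifies there. By Hasse's norm theorem $t=x\bar x$. Away from $S$, the ideal $\fa/(x)$ times its conjugate is trivial, so it has the form $\fb/\bar\fb$. Moreover $\fb=(y)$ away from $S$ for some $y$. The solution $b\,\delta(xy/\bar y)$ satisfies \eqref{eq:special}.

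\emph{A group containing its values.} For each conductor $e\mid f$ of an odd Dirichlet character put
\[
\theta_e=\sum_{a\in(\Z/f)^\times}(a\bmod e)\,\sigma_a^{-1},\qquad\sigma_a(\zeta_f)=\zeta_f^a.
\]
Taking the norm to $\Q(\zeta_e)$ and applying Stickelberger's theorem \cite[Theorem 6.10]{Was} shows that $\fa^{\theta_e}$ is principal for every fractional ideal $\fa$ of $\Z[\zeta_f]$. So $(\fa/\bar\fa)^{\theta_e}$ has a generator $x$ with $x\bar x=1$, and \cite{LS} finds it. Do this for the primes $\fa$ above $S$ and for the ideals $\fc_\sigma$, taken prime to $f$. Let $Y$ consist of these generators, $\zeta_f$, the values of $s$ and $\alpha$, and all their Galois conjugates. Define $U$ and $U'$ as in Lemma \ref{lem:saturate}.

An odd character $\chi$ of conductor $e$ sends $\theta_e$ to a non-zero multiple of the Bernoulli number $B_{1,\bar\chi}$, which is non-zero. The ideal of the integral group ring generated by the $(1-\iota)\theta_e$ therefore contains a positive integer multiple of $1-\iota$. For $b$ as in \eqref{eq:special}, a power of $b_\sigma/\bar b_\sigma$ thus generates the same ideal of $\Z[\zeta_f]$ as some $x\in\langle Y\rangle$ with $x\bar x=1$. By Kronecker's theorem their quotient is a root of unity. Since $b_\sigma^2=s_\sigma b_\sigma/\bar b_\sigma$, we get $b_\sigma\in U$. The order of $U/U'$ is prime to $|\Gamma|$, so $H^2(\Gamma,U')\to H^2(\Gamma,U)$ is injective. Hence $\alpha$ has a solution in $U'$.

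\emph{Computing a solution.} Ge's algorithm presents $U'$ as a $\Gamma$-module, and $\delta b=\alpha$ becomes a linear system over $\Z$. Solving it gives the $b_\sigma$ as power products with exponents of polynomial bit length. Put $z=\prod_\tau b_\tau$. Then
\[
b_\sigma^{|\Gamma|}\,\sigma(z)/z=\prod_\tau\alpha(\sigma,\tau).
\]
Let $x$ be the power product obtained by dividing the exponents of $z$ by $|\Gamma|$ and rounding down. The displayed identity shows that $b\,\delta x$ has polynomial height. We evaluate it modulo a large power of a prime at which all the generators are units, and recover its coefficients by rational reconstruction.
\end{proof}

We will apply this proposition repeatedly, so we need to shorten solutions between applications.

\begin{lemma}\label{lem:reduce}
From any solution $b$ of a cocycle $\beta$ one can compute, in polynomial time, a solution whose size is polynomial in $f$ and the size of $\beta$ alone.
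\end{lemma}

\begin{proof}
For each place $v$ put $m_v=\max_\tau|b_\tau|_v$. From $b_\sigma\sigma(b_\tau)=\beta(\sigma,\tau)b_{\sigma\tau}$ we get
\[
\min_\tau|\beta(\sigma,\tau)|_v\le|b_\sigma|_v\,m_{\sigma^{-1}v}/m_v\le\max_\tau|\beta(\sigma,\tau)|_v.
\]
Multiply the archimedean $m_v$ by a common constant so that the $m_v$ satisfy the product formula. The inequalities are unchanged. Lattice reduction in $\sum_\tau b_\tau\Z[\zeta_f]$ finds $x\ne0$ with $|x|_v\le m_v$ at finite places and $|x|_v\le2^{O(f)}m_v$ at infinite places. By the product formula, the sum of $\bigl|\log(|x|_v/m_v)\bigr|$, weighted by local degrees, is $O(f^2)$. Hence each value of $b\,\delta x$ has height $O\bigl(f^2+\sum h(\beta(\sigma,\tau))\bigr)$.
\end{proof}

\begin{theorem}\label{thm:solve}
Let $(\alpha,\fc)$ be prepared, and let $N$ be a power of two. Given a totally positive solution of $(\alpha\bar\alpha)^N$, one can solve $\alpha$ in polynomial time.
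\end{theorem}

\begin{proof}
\emph{The case $N=1$.} Let $s$ be the given solution. Write $(s)/(\fc\bar\fc)=\delta\fd$ with $\fd$ an ideal of $L^+$. Let $p$ be the least prime congruent to $-1$ modulo $f$, put $M=fp$, and choose a prime $\fp\mid p$ of $L^+$. This prime is inert in $L$.

Lemma \ref{lem:sample} gives a totally positive $\lambda\in L^+$ with $\lambda\fd=\fr\fb^2$ away from $M$. We require $\lambda$ to be a square at all places above $M$ other than $\fp$, and we prescribe the parity of its valuation at $\fp$. By reciprocity, one of the two parities forces $\fr$ to split in $L$. For that parity, $\lambda\fd=\fe\bar\fe$ away from $M$, for a known ideal $\fe$. Now apply Proposition \ref{prop:core} over $\Q(\zeta_M)$, with the cochains $\fc\,\delta\fe$ and $s\,\delta\lambda$.

\emph{Halving the exponent.} Let $N>1$ and $\beta=(\alpha\bar\alpha)^{N/2}$. This cocycle is prepared by $(\fc\bar\fc)^{N/2}$, and it has an unknown totally positive solution $s_0$. If $\iota\notin\Gamma$, extend all these real cochains to $\Gamma\times\langle\iota\rangle$ through the projection. So we may assume $\iota\in\Gamma$ during this step.

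Since $\beta\bar\beta=\beta^2$, the first case gives a solution $b$ of $\beta$, which we shorten by Lemma \ref{lem:reduce}. We have $b=s_0\,\delta x$ for an unknown $x$. The element $s_0(\iota)$ is the totally positive square root of $b_\iota\bar b_\iota$, so we can compute $\bar x/x=b_\iota/s_0(\iota)$. Find $x_1$ with $\bar x_1/x_1=\bar x/x$. Then $b/\delta x_1=s_0\,\delta x_2$ with $x_2=x/x_1$ real. All the signs of $\delta x_2$ are known. Linear algebra over $\FF_2$ and weak approximation give a real $x_3$ such that $\delta x_3$ has those signs.

Then $b/\delta(x_1x_3)$ is a totally positive solution of $\beta$. Its size is polynomial in $f$ and the size of $\beta$, whatever the size of the previous solution. After $\log_2N$ such steps we reach the first case.
\end{proof}

\section{Decomposing algebras with non-trivial Schur index}\label{sec:index}

A module for a crossed product is an $L$-vector space with semilinear operators $u_\sigma$. It is simple exactly when its $L$-dimension is the Schur index $m$. To construct one, it suffices to solve the cocycle over a Galois extension $E/K$ of degree $m$.

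Indeed, let $L'/K$ be a Galois extension containing $L$ and $E$, and suppose the inflation of $\alpha$ equals $\delta b$ on $\Gal(L'/E)$. Let $u_\sigma$ act on $L'$ as $b_\sigma\sigma$, for $\sigma$ in this subgroup. Inducing to $\Gal(L'/K)$ gives a module of $L'$-dimension $m$. Its fixed space under the $u_\sigma$ with $\sigma\in\Gal(L'/L)$ is the required module.

The field $E$ that we use need not be abelian over $\Q$, so Section \ref{sec:split} does not apply to it. Instead we identify $\alpha$, over a cyclotomic field, with a cyclic cocycle that splits over $E$ by construction.

Galois characters will take values in $\Q/\Z$, and $[\,\cdot\,]$ denotes the representative in $[0,1)$. A character $\psi$ of $K$ cuts out a cyclic extension $K_\psi$. For $y\in K^\times$ it defines the cyclic cocycle
\[
(\psi,y)(\sigma,\tau)=y^{[\psi(\sigma)]+[\psi(\tau)]-[\psi(\sigma\tau)]}.
\]
Suppose $\psi$ has order $N$, $\psi(\gamma)=1/N$, and $y=\Nm_{K_\psi/K}w$. Then
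\begin{equation}\label{eq:norm}
(\psi,y)=\delta b,\qquad b_\sigma=\prod_{0\le i<N[\psi(\sigma)]}\gamma^i(w).
\end{equation}
The same formula holds for ideals.

\begin{theorem}\label{thm:cyclo}
The simple module of a cyclotomic algebra with $L=\Q(\zeta_f)$ can be constructed in time polynomial in $f$.
\end{theorem}

\begin{proof}
We may assume $4\mid f$. Factor the cocycle into its primary parts. Tensor products over $L$ multiply cocycles and dimensions, and the index is the product of the indices of the parts. So we may assume that the values of $\alpha$ have $\ell$-power order. Let $A$ be its Brauer class. The index $m$ equals the order of $A$, so it is a power of $\ell$ dividing $f$. If $m=1$, use Proposition \ref{prop:core} with $s=1$ and $\fc=1$.

Assume $m>1$, and let $\Sigma$ be the set of places where $A$ ramifies. They all divide $f\infty$. Since $\sigma_a(\alpha)=\alpha^a$, we have
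\[
a\operatorname{inv}_{\sigma_av}A=\operatorname{inv}_vA.
\]
This is the relation of Benard and Schacher \cite{BS}. It implies that $\zeta_m\in K$, and that $p\equiv1\pmod\ell$ for every prime $p\ne\ell$ below $\Sigma$. It also gives $\bar A=-A$. Thus for odd $\ell$, no place in $\Sigma$ is fixed by $\iota$.

If $K=\Q$ then $m=2$. Take $E=\Q(\sqrt{-r})$, where $r$ is the product of the primes dividing $f$. This field has local degree two throughout $\Sigma$, so it splits $A$, and Proposition \ref{prop:core} applies over $E$. From now on $K\ne\Q$.

\emph{Step 1: a character of large order.} Let $\ell^k$ be the least power of $\ell$ exceeding $f^4$. Let $\eta_0$ be a Dirichlet character modulo $\ell^k$ of the largest possible $\ell$-power order, chosen odd if $\ell=2$. We regard it as a character of $K$, and call its order $N$. Then $N>m$, and $\eta_0$ has order greater than $m$ over $K_v$ for each finite $v\in\Sigma$. Above $\ell$ this follows from ramification. Above $p\ne\ell$ it holds because $p\le f$, $p\equiv1\pmod\ell$ and $[K:\Q]\le f$.

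\emph{Step 2: the field $E$.} We choose $t\in K^\times$ that is negative at the real places of $\Sigma$, and that is not an $\ell$th power in $K_vK_{\eta_0}$ for any finite $v\in\Sigma$. The group $K_v^\times/K_v^{\times\ell}$ has order at least $\ell^2$, and only $\ell$ of its classes become trivial in this cyclic extension. So suitable local classes exist and are found by random trial.

For $\ell=2$, Lemma \ref{lem:sample} gives such a $t$ with $(t)=\fq\fb^m$ away from $f$, where $\fq$ has degree one. For odd $\ell$, use the lemma to find $t_1$ of that shape which satisfies the condition at one place of each conjugate pair in $\Sigma$ and is an $m$th power at the other. Then put $t=t_1/\bar t_1$.

Let $E=K(t^{1/m})$ and let $\kappa$ be its Kummer character. It has order $m$, both globally and at every $v\in\Sigma$. For odd $\ell$, complex conjugation inverts both $t$ and $\zeta_m$, so it fixes $\kappa$.

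\emph{Step 3: a field in which sampling is fast.} Choose distinct primes $q_1,q_2\equiv1\pmod{2f}$ of magnitude $f^{O(1)}$, and characters $\chi_1,\chi_2$ of order $m$ with these conductors. They are even. Put $M=f\ell^kq_1q_2$, and for $j_1,j_2\in\Z/m$ put
\[
\eta=\eta_0+j_1\chi_1+j_2\chi_2,\qquad\psi=\eta-\kappa,\qquad F=K_\psi.
\]
As $m\psi=m\eta=m\eta_0\ne0$, both $\eta$ and $\psi$ have order $N$.

The ideal $(t)$ is the $m$th power of a known ideal, times known primes. We can therefore write down an order of $K_\eta E$ whose discriminant has known prime factors, and from it compute an integral basis of $F$. The pair $(F,M)$ is admissible. For odd $\ell$ this is because $[F:K]$ is odd. For $\ell=2$, the extension $F/K$ is unramified outside $M\fq\infty$, and $\fq$ has a conjugate different from itself since $K\ne\Q$.

Fix a polynomially bounded $\Lambda$ that serves in Lemma \ref{lem:sample} for all $m^2$ fields $F$. We claim that $R(F,\Lambda)=\Lambda^{O(1)}$ for at least one of them. The rational prime below $\fq$ contributes at most $1$ to $\log R$. For any other $p>\Lambda^2$, we have $\nu_F(p)=0$ unless $p$ splits completely in $K$ and $m\eta_0(p)=0$. In that case a prime $\fp\mid p$ of $K$ contributes $N$ if $\psi(\fp)=0$, and nothing otherwise. For random $j_1,j_2$, the probability that $\psi(\fp)=0$ is at most $1/|\langle\chi_1(p),\chi_2(p)\rangle|$. The average of $\nu_F(p)$ is therefore at most
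\[
g(p)=\frac{[K:\Q]\,N\cdot\mathbf 1[\,p\text{ splits completely in }K,\ m\eta_0(p)=0\,]}{|\langle\chi_1(p),\chi_2(p)\rangle|}.
\]
This depends only on $p$ modulo $M$. On $(\Z/M)^\times$ the numerator has mean $m$ and is independent of the denominator. The reciprocal of the denominator has mean at most
\[
\sum_{\ell^i\mid m}\ell^{-i}\,\frac{\ell^{2i}}{m^2}\le\frac2m.
\]
So $g$ has mean at most $2$, and \eqref{eq:BT} proves the claim. We run the remaining steps for all $m^2$ choices in parallel, and stop when one finishes.

\emph{Step 4: a norm from $F$ that represents $A$.} Let $v\in\Sigma$ be finite. Since $m\psi_v=m\eta_{0,v}\ne0$, the groups $\langle\psi_v\rangle$ and $\langle\eta_{0,v}\rangle$ have the same subgroup of order $\ell$. By the choice of $t$, that subgroup is not contained in $\langle\kappa_v\rangle$. So $\kappa$ still has order $m$ over a completion $F_{v'}$ above $v$. The same holds for real $v\in\Sigma$, where $\eta_v=\kappa_v\ne0$ and so $F_{v'}$ is real.

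Over $F$ we have $\eta=\kappa$. Hence
\[
\operatorname{inv}_v(\eta,\Nm_{F_{v'}/K_v}w)=\operatorname{inv}_{v'}(\kappa,w)
\]
takes every value in $\frac1m\Z/\Z$ as $w$ runs over $F_{v'}^\times$.

Put $A'=A$ if $\ell=2$, and $A'=\frac{m+1}2A$ if $\ell$ is odd. We find $w_0\in F^\times$ such that $(\eta,\Nm w_0)$ and $A'$ have the same invariants at all $v\mid M\infty$. For each $v\in\Sigma$ separately, try random classes modulo $N$th powers at one $v'\mid v$, and test the local index of the quotient cocycle. Each trial succeeds with probability $1/m$. Take the trivial class at all other places above $M\infty$, and combine the choices by weak approximation.

Lemma \ref{lem:sample} now gives $w$ in the same local classes, with $(w)=\fr\fb_1^N$ away from $M$. Put $y=\Nm_{F/K}w$. The classes $(\eta,y)$ and $A'$ agree at every place except possibly the prime $\Nm_{F/K}\fr$. By reciprocity they agree there too. Thus they are equal, and that prime splits completely in $K_\eta$. So away from $M$, the ideal $(y)$ is the norm of a known ideal of $K_\eta$.

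If $\ell$ is odd, complex conjugation fixes $\psi$, so $\iota$ extends to an automorphism $\tilde\iota$ of $F$. Replace $w$ by $w/\tilde\iota(w)$ and $y$ by $y/\bar y$. The class of $(\eta,y)$ becomes $A'-\bar A'=2A'=A$, and $(y)$ is still the norm of a known ideal away from $M$.

\emph{Step 5: solving the cocycle over $E$.} The cocycle $\beta=\alpha/(\eta,y)$ on $\Gal(\Q(\zeta_M)/K)$ is a coboundary, and \eqref{eq:norm} for ideals prepares it. For odd $\ell$ we have $\beta\bar\beta=1$. For $\ell=2$, the cochain $\sigma\mapsto(y\bar y)^{-N[\eta(\sigma)]}$ is a totally positive solution of $(\beta\bar\beta)^N$. In both cases Theorem \ref{thm:solve} finds $b$ with $\delta b=\beta$.

Put $L'=\Q(\zeta_M)E$, which contains $F$. Since $y=\Nm_{F/K}w$, formula \eqref{eq:norm} gives $b'$ with $\delta b'=(\psi,y)$. On $\Gal(L'/E)$ we have $\psi=\eta$, and hence $\alpha=\delta(bb')$. The construction at the start of this section finishes the proof.
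\end{proof}

\section{Algorithms}\label{sec:alg}

Theorems \ref{thm:BW} and \ref{thm:cyclo} produce modules whose lengths are prime to a chosen $\ell$. A B\'ezout identity then gives a module of length one.

\begin{algo}[Construct an irreducible constituent]\label{alg:irr}\ \\
\textbf{Input:} Generators of $G$ and a simple component $A$ of $\spn(G)$.\\
\textbf{Output:} The simple $A$-module.
\begin{enumerate}
\item Compute the length $a$ of $A$ over itself. If $a=1$, return $A$.
\item For each prime $\ell\mid a$, find a cyclotomic algebra $B_\ell\subseteq A$ by Theorem \ref{thm:BW}.
\item Find its simple module by Theorem \ref{thm:cyclo}. Embed it in $B_\ell$ as a left ideal $I_\ell$, by solving a linear system. Let $a_\ell$ be the length of $AI_\ell$.
\item Find integers $0\le x_\ell<a$ and $x\ge0$ with $\sum_\ell x_\ell a_\ell=1+xa$.
\item Choose random homomorphisms $A^{\oplus x}\to\bigoplus_\ell(AI_\ell)^{\oplus x_\ell}$ until one is injective. Return its cokernel.
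\end{enumerate}
\end{algo}

\begin{algo}[Decompose a rational representation]\label{alg:block}\ \\
\textbf{Input:} Generators of a finite group $G\le\GL_d(\Q)$.\\
\textbf{Output:} The representations $\rho_k$ and the matrix $Q$.
\begin{enumerate}
\item Find the simple components $A_k$ of $\spn(G)$, and their simple modules $V_k$ by Algorithm \ref{alg:irr}.
\item For each $k$, run through a basis of $\Hom_G(V_k,V)$. Keep a map whenever its image is not contained in the sum of the images already kept.
\item Concatenate the matrices of the maps kept to form $Q$.
\end{enumerate}
\end{algo}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In Algorithm \ref{alg:irr} we have $\ell\nmid a_\ell$ for every prime $\ell\mid a$. So the $a_\ell$ generate $\Z/a$, and step 4 succeeds. All lengths are at most $d$, so the modules in step 5 have polynomial dimension. Their lengths differ by one. An injection therefore exists, and its cokernel is simple. Injectivity is implied by the non-vanishing of a suitable minor. By the Schwartz--Zippel lemma it holds with probability at least $1/2$ when the coefficients on a basis of homomorphisms are drawn from a polynomially large range.

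In Algorithm \ref{alg:block} every non-zero image is simple. The images kept thus form a direct sum, and they exhaust $V$. On each of them $G$ acts by the matrices $\rho_k$. All steps take polynomial time by Section \ref{sec:tools} and Theorems \ref{thm:BW} and \ref{thm:cyclo}.
\end{proof}

\begin{corollary}\label{cor:abelian}
Let $K\subseteq\Q(\zeta_f)$. Given generators of a finite subgroup $G\le\GL_d(K)$, Problems \ref{prob:irr} and \ref{prob:block} can be solved over $K$ in time polynomial in $f$ and the input size.
\end{corollary}

\begin{proof}
Put $L=\Q(\zeta_f)$ and $J=\langle\zeta_f\rangle\rtimes\Gal(L/K)$. Acting on $L$, the finite group $J$ spans $\End_K(L)$ over $\Q$. So the $\Q[J\times G]$-submodules of $L\otimes_KK^d$ are exactly the spaces $L\otimes_KW$, with $W$ a $KG$-submodule. Apply Theorem \ref{thm:main} to $J\times G$, and take the vectors fixed by $\Gal(L/K)$ in each summand.
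\end{proof}

Restricting scalars and applying Corollary \ref{cor:abelian} also rewrites a representation over any given subfield of $K$ over which it can be realised. Theorem \ref{thm:solve} has a further consequence that involves no group.

\begin{corollary}
Let $K\subseteq K'\subseteq\Q(\zeta_f)$, with $K'/K$ cyclic of $2$-power degree. Given $y\in K^\times$ and the factorisation of $(y)$, one can decide whether $\Nm_{K'/K}x=y$ has a solution, and find one if so, in time polynomial in $f$ and the input size.
\end{corollary}

\begin{proof}
Write $K'=K_\eta$, with $\eta$ of order $N$. The local indices of $(\eta,y)$ decide solvability. If there is a solution, the factorisation gives an ideal of norm $(y)$, and \eqref{eq:norm} prepares the cocycle. Theorem \ref{thm:solve} applies with the cochain $(y\bar y)^{N[\eta(\sigma)]}$. Descend the resulting solution $b$ to $K'$ and take $x=b_\gamma$, where $\eta(\gamma)=1/N$.
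\end{proof}

\section{Examples}\label{sec:ex}

The five-dimensional irreducible representation of $A_5$ illustrates the last two steps of Algorithm \ref{alg:irr}. Its span is $A\cong M_5(\Q)$. For an involution $g$, the left ideals $A(1+g)$ and $A(1-g)$ have lengths $3$ and $2$. Neither is simple, but the cokernel of a generic map from the second to the first is.

Example \eqref{eq:example} with $p=3$ shows why Proposition \ref{prop:core} enlarges the cyclotomic field. Here $L=\Q(\zeta_{12})$, $\Gamma=\langle\sigma\rangle$ with $\sigma(i)=-i$, and we must solve $b\,\sigma(b)=-1$. One solution is $b=\zeta_3+\zeta_3^2i$. However, no solution in $L$ satisfies $b\bar b=1$. Such a solution would have $\iota\sigma(b)=-b$, so $b=\sqrt{-3}\,u$ with $u\in\Q(i)$ and $u\bar u=1/3$, which is impossible. The obstruction disappears once all primes dividing $f$ split in $L/L^+$.

Finally, a finite Coxeter group with Coxeter matrix $(m_{ij})$ is split by the abelian field generated by the numbers $\cos(\pi/m_{ij})$. Corollary \ref{cor:abelian} decomposes its representations over this field exactly into absolutely irreducible ones. The time is polynomial in the input size and the least common multiple of the $m_{ij}$. For Weyl groups, including $S_n$, the field $\Q$ suffices.

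\section{Future work}\label{sec:future}

Randomness enters through the matrix group routines and through the choice of large primes. We do not know whether Theorem \ref{thm:main} has a deterministic version. We also do not know whether Corollary \ref{cor:abelian} extends to arbitrary number fields. For the quaternion group alone, this would require solving $x^2+y^2=-1$ in a general field of large degree.

The two halves of the algorithm can be used separately. In particular, Theorem \ref{thm:BW} and the B\'ezout step could be combined with existing norm equation solvers, which may be faster than Section \ref{sec:index} when the centre has small degree. It remains to be seen whether this improves on current implementations.

\end{document}
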